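\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\newcommand{\red}{\operatorname{red}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Val}{\mathsf{Val}}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\Hor}{\mathsf{Hor}}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\Prod}{\mathsf{Prod}}
\newcommand{\One}{\mathsf{One}}
\newcommand{\PT}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}

\begin{document}

\title[Inverting Arboreal Covers]{Inverting Arboreal Covers:\\ The Complexity of Canonisation for Counting Logics}
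\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Equivalence of finite graphs in the $k$-variable counting logic $C^k$ has a polynomial-time complete invariant, given by the Weisfeiler--Leman algorithm. Otto asked whether a graph can be recovered from this invariant in polynomial time, and whether canonical representatives of the equivalence classes can be computed. We answer both questions for every $k\geq 3$, under standard complexity assumptions. Recognising the invariants of graphs is NP-complete, and inversion is possible in polynomial time if, and only if, $\PT=\NP$. Canonisation for $C^k$ is as hard as canonisation for any polynomial-time invariant that determines the length of its input; it would imply $\NP=\mathrm{UP}$ and the collapse of the polynomial hierarchy. Without counting, canonisation is possible exactly when $\PT=\NP$, which sharpens a theorem of Grohe. The proofs encode a solution of a system of bilinear equations in a graph whose arboreal cover depends only on the system.
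\end{abstract}

\maketitle

\section{Introduction}

The finite-variable logic $L^k$ and its counting extension $C^k$ are basic tools of descriptive complexity. Their equivalence relations are captured by pebble games \cite{Imm82,Hel96}, and equivalence in $C^k$ is the relation decided by the $(k-1)$-dimensional Weisfeiler--Leman algorithm \cite{CFI92}. Both relations have complete invariants computable in polynomial time \cite{DLW95,Ott97a}. Otto \cite{Ott97a} proposed to go back from invariants to structures. A polynomial-time \emph{inversion} of the invariant gives a \emph{canonisation}, which selects one structure in each equivalence class, and this in turn gives a logic for the polynomial-time queries that respect the equivalence. He carried out this programme for $k=2$ \cite{Ott97b}, and posed it as a problem for $k\geq 3$.

For $L^k$, Grohe \cite{Gro98} proved that polynomial-time canonisation would imply $\NP\subseteq\PT/\mathrm{poly}$, and obtained related results on inversion; see also \cite{Gro02}. For $C^2$, the theory was refined by Kiefer, Schweitzer and Selman \cite{KSS22}. For $C^k$ with $k\geq 3$, both inversion and canonisation have, to our knowledge, remained open. Here all equivalent structures have the same size, so hardness cannot come from the search for a small model. We are thus led to ask:

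\vspace{0.5em}
\begin{center}
\fbox{How hard is it to find a graph with prescribed behaviour in the pebble game?}
\end{center}
\vspace{0.5em}

Our approach has a parallel in the theory of arboreal categories of Abramsky and Reggio \cite{AR23}, which axiomatises the game comonads of \cite{ADW17,AS21}. That theory separates a static structure from its \emph{cover}, a tree-shaped process which explores the structure with bounded resources. Logical equivalences become relations between covers: bisimilarity for $L^k$, and isomorphism for $C^k$. Moreover, processes are objects in their own right, and can be built without any structure at hand.

Similarly, from a system of equations $\Sigma$ we build a process, without knowing whether $\Sigma$ is solvable. Each solution gives a graph having this process as its cover, and any graph with this cover reveals a solution. The graph stores the variables as twists in the sense of Cai, F\"urer and Immerman \cite{CFI92}, which keep moving away from the pebbles. Linear relations between such twists are easy to enforce. The main new ingredient is a gadget which enforces \emph{bilinear} relations while keeping the twists hidden. It is modelled on the cup product in cohomology, and its role resembles that of the witness-indistinguishable proofs of \cite{GOS12}.

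For every $k\geq 3$, and already on simple graphs, we obtain the following.
\begin{itemize}
\item The set of $C^k$-invariants is NP-complete, and these invariants can be inverted in polynomial time if, and only if, $\PT=\NP$ (Theorem~\ref{t:inversion}).
\item $C^k$ has polynomial-time canonisation if, and only if, every length-determining polynomial-time invariant does (Theorem~\ref{t:counting}). This would collapse the polynomial hierarchy.
\item $L^k$ has polynomial-time canonisation if, and only if, $\PT=\NP$ (Theorem~\ref{t:plain}).
\end{itemize}
Since $\PT=\NP$ makes all these tasks easy, some complexity assumption is unavoidable.

Section~\ref{s:prelim} fixes the language of processes and two coding devices. Section~\ref{s:systems} associates structures with bilinear systems, and Section~\ref{s:cover} computes their covers. In Section~\ref{s:recover} we extract solutions from equivalent graphs. The main results follow in Section~\ref{s:main}.

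\section{Preliminaries}\label{s:prelim}

Fix $k\geq 3$. Graphs are finite, simple and non-empty, and $|G|$ is the number of vertices of $G$. A \emph{coloured graph} carries in addition a list of unary predicates, its \emph{colours}, which may overlap. We write $[\varphi]\in\F$ for the truth value of a statement $\varphi$.

\subsection{Processes and covers}

\begin{defi}
A \emph{process} is a finite set of states, one of them initial, with the following data.
\begin{enumerate}[label=(\roman*)]
\item Each state has a \emph{label}, consisting of a domain $D\subseteq\{1,\dots,k\}$ and a truth value for each atomic formula (adjacency, equality or colour) in the variables $x_i$, $i\in D$. The initial state has empty domain.
\item For each $j\leq k$, each state has a non-empty finite family of \emph{$j$-successors}, possibly with repetitions. These have domain $D\cup\{j\}$, and agree with the state on the atomic formulas not involving $x_j$.
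\end{enumerate}
\end{defi}

\begin{exa}
The states of the process $\Pi(G)$ of a (coloured) graph $G$ are the partial maps $s$ from $\{1,\dots,k\}$ to the vertices, labelled by their atomic types. The $j$-successors of $s$ are the maps $s[j\mapsto x]$, one for each vertex $x$. The unfolding of $\Pi(G)$ is the tree of plays which underlies the pebbling cover of $G$ in \cite{AR23}, with equality recorded.
\end{exa}

A \emph{bisimulation} between two processes is a relation containing the pair of initial states, such that related states have the same label, and each $j$-successor of either state is related to a $j$-successor of the other. It is a \emph{counting bisimulation} if, for each $j$, the two families of $j$-successors can be matched bijectively by related states. We write $\Pp\sim\Qq$ and $\Pp\approx\Qq$, respectively, when such relations exist. Thus $\Pp\approx\Qq$ says that the unfoldings are isomorphic. The game characterisations take the following form.

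\begin{thm}[\cite{Imm82,Hel96}; see also \cite{AS21,AR23}]
Graphs $G$ and $H$ are $L^k$-equivalent if, and only if, $\Pi(G)\sim\Pi(H)$. They are $C^k$-equivalent if, and only if, $\Pi(G)\approx\Pi(H)$.\qed
\end{thm}

Formulas of $L^k$ can be evaluated in any process: atoms are read from the label, and $\exists x_j$ ranges over the $j$-successors. Bisimilar processes satisfy the same sentences, and $\Pi(G)$ satisfies the same sentences as $G$.

Every process $\Pp$ has a \emph{reduced form} $\red(\Pp)$. Delete the unreachable states and sort the others by label. Refine this ordered partition repeatedly, and lexicographically, by the number of $j$-successors in each class. When it is stable, collapse each class to a state. This takes polynomial time. We have $\Pp\approx\red(\Pp)$, and $\Pp\approx\Qq$ if, and only if, $\red(\Pp)=\red(\Qq)$.

\begin{defi}
The \emph{$C^k$-invariant} of $G$ is $\inv(G)=\red(\Pi(G))$, with successors listed with their repetitions. An \emph{inversion} is an algorithm which, on input $\inv(G)$, returns a graph $H$ with $\inv(H)=\inv(G)$. A \emph{canonisation} for an equivalence relation is a map $g$ such that $g(x)$ is equivalent to $x$, and $g(x)=g(y)$ whenever $x$ and $y$ are equivalent.
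\end{defi}

Up to encoding, $\inv(G)$ is the invariant of \cite{Ott97a}: the stable colouring of $k$-tuples together with its numerical parameters. Note that $|G|$ is the number of $1$-successors of its initial state.

\subsection{Removing colours}

Let $\Gamma$ have colours $P_1,\dots,P_t$, where $P_1$ and $P_2$ hold everywhere. The uncoloured graph $\Gamma^\flat$ is obtained by adding \emph{auxiliary vertices}: a path $w_0,\dots,w_t$, with two pendant leaves on $w_0$ and one on each other $w_i$. For $i\geq1$, we join $w_i$ to all vertices of colour $P_i$.

The same can be done to a process $\Pp$ in which $P_1$ and $P_2$ hold everywhere. A state of $\Pp^\flat$ is a pair $(s,m)$, with $s$ a state of $\Pp$ and $m$ a partial map from $\{1,\dots,k\}$ to the auxiliary vertices. Pebble $j$ lies on $m(j)$ if this is defined, and is otherwise described by $s$; this determines the label. There is one $j$-successor $(s',m\setminus j)$ for each $j$-successor $s'$ of $s$, and one $j$-successor $(s,m[j\mapsto w])$ for each auxiliary vertex $w$.

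\begin{lem}\label{l:flat}
The following statements hold:
\begin{enumerate}[label=(\alph*)]
\item $\Pi(\Gamma)^\flat\approx\Pi(\Gamma^\flat)$, and the operation $\flat$ preserves $\sim$ and $\approx$.
\item If $\Pi(H)\sim\Pp^\flat$, then from $H$ and $t$ we can compute in polynomial time a coloured graph $H^\sharp$, with $|H^\sharp|\leq|H|$, satisfying every $L^3$-sentence true in $\Pp$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), relate $(s,m)$ to the map which is $m$ where $m$ is defined and $s$ elsewhere. A (counting) bisimulation lifts along $\flat$ by keeping $m$ the same on both sides.

For (b), the following properties are expressible with three variables. A \emph{leaf} has exactly one neighbour, and a \emph{path vertex} is adjacent to a leaf. The formula $\pi_0$ says ``adjacent to two leaves''. The formula $\pi_{i+1}$ says ``a path vertex with a neighbour satisfying $\pi_i$'', and for $i\geq1$ it also says ``not $\pi_{i-1}$''. For $i\geq 1$, the formula $\theta_i$ says ``neither a leaf nor a path vertex, and with a neighbour satisfying $\pi_i$''.

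In $\Pp^\flat$, any pebble can be moved to any auxiliary vertex without disturbing the others, and every non-auxiliary pebble is adjacent to $w_1$ and $w_2$. Hence the leaves are exactly the pendant leaves, $\pi_i$ defines $w_i$, and $\theta_i$ defines $P_i$. By induction on formulas, a sentence holds in $\Pp$ exactly when its relativisation to $\theta_1$, with $\theta_i$ in place of $P_i$, holds in $\Pp^\flat$. This translation stays in $L^3$. So we take $H^\sharp$ to be the subgraph of $H$ defined by $\theta_1$, coloured by the $\theta_i$. These sets are computed by recursion on $i$.
\end{proof}

\subsection{Sorted structures}

A \emph{schema} consists of finitely many sorts, a family of non-empty sets of sorts called \emph{scopes}, and relation symbols, each with a scope. Singletons are scopes, and so are non-empty subsets of scopes. A \emph{structure} $\M$ assigns a non-empty finite set to each sort. It interprets a symbol with scope $\sigma$ by a set of \emph{$\sigma$-tuples}, that is, tuples with one entry for each sort in $\sigma$.

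The coloured graph $\Gamma(\M)$ has a vertex for each scope $\sigma$ and each $\sigma$-tuple. This vertex is joined to its restrictions to the proper subscopes of $\sigma$. There are two colours which hold everywhere, one colour for each scope, and one for each relation.

A \emph{scoped sentence} is a prenex sentence whose variables have pairwise distinct sorts, which together form a scope. Such sentences may have many variables, but three suffice to express them in $\Gamma(\M)$.

\begin{lem}\label{l:sorted}
For each schema there is an $L^3$-sentence $\chi$, using only the colours of scopes and true in every $\Gamma(\M)$, with the following property. Every coloured graph $\Gamma'\models\chi$ determines in polynomial time a structure $\M'$, whose sorts are sets of vertices of $\Gamma'$. Each scoped sentence $\varphi$ has a translation $\varphi^*\in L^3$, using only the colours of scopes and of the relations in $\varphi$, such that $\Gamma'\models\varphi^*$ if, and only if, $\M'\models\varphi$. If $\Gamma'=\Gamma(\M)$, then $\M'\cong\M$.
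\end{lem}
\begin{proof}
Let $\chi$ say the following.
\begin{itemize}
\item The colours of the scopes are non-empty and partition the vertices.
\item If $\rho\subsetneq\sigma$, each $\sigma$-vertex has exactly one $\rho$-neighbour, its \emph{restriction}. Restrictions compose.
\item If $\sigma$ is the disjoint union of scopes $\rho$ and $\tau$, then each $\rho$-vertex and $\tau$-vertex have a common $\sigma$-neighbour. Two $\sigma$-vertices with a common $\rho$-neighbour and a common $\tau$-neighbour are equal.
\end{itemize}
Each statement needs three variables. Interpret a sort $S$ by the $\{S\}$-vertices. By induction on $|\sigma|$, the $\sigma$-vertices correspond bijectively to the $\sigma$-tuples, and restrictions correspond to projections. Read each relation from its colour on the vertices of its scope.

Suppose the variables of $\varphi$ have sorts $S_1,\dots,S_n$, in order of quantification. Translate the $i$-th quantifier by the same quantifier over the $\{S_1,\dots,S_i\}$-vertices adjacent to the vertex chosen before it, if there is one. Evaluate each atom at the appropriate restriction of the last vertex. Variables can be reused throughout.
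\end{proof}

\section{Bilinear Systems}\label{s:systems}

\subsection{Systems and their solutions}

\begin{defi}
A \emph{bilinear system} $\Sigma$ has \emph{left} variables $p$ and \emph{right} variables $q$, each declared to be a \emph{scalar} or a \emph{vector}. It is a non-empty set of equations
\[
\ve\colon\qquad \sum_{(p,q)\in T_\ve} p\cdot q=c_\ve \qquad (c_\ve\in\F).
\]
Each equation has one or two terms and no repeated variable. A term multiplies two scalars or two vectors, and at most one term of each equation multiplies vectors. Every variable occurs in some equation.

An \emph{assignment} $\alpha=(a,b)$ \emph{of dimension $d$} gives values $a_p$ and $b_q$ to the variables, in $\F$ for scalars and in $\F^d$ for vectors. It is a \emph{solution} if it satisfies all the equations, with the standard dot product.
\end{defi}

We call $\F$ or $\F^d$, as appropriate, the \emph{space} of a variable. For families $x=(x_p)$ and $y=(y_q)$, put $\beta_\ve(x,y)=\sum_{(p,q)\in T_\ve}x_p\cdot y_q$. Thus $\ve$ reads $\beta_\ve(a,b)=c_\ve$. Any single equation is solvable in every dimension $d\geq1$.

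\begin{exa}\label{e:circuit}
Let $D$ be a circuit of \textsc{nand} gates with output wire $o$. The system $\Sigma_0(D)$ has scalars $1^L,1^R$, and scalars $w^L,w^R$ for each wire $w$. Its equations are
\[
1^L\cdot 1^R=1,\qquad w^L\cdot 1^R+1^L\cdot w^R=0,\qquad w^L\cdot 1^R+w_1^L\cdot w_2^R=1,
\]
the second for each wire and the third for each gate $w=\textsc{nand}(w_1,w_2)$. Its solutions correspond to the evaluations of $D$. Adding $o^L\cdot 1^R=1$ gives a system $\Sigma(D)$ whose solutions correspond to the satisfying inputs.
\end{exa}

\subsection{The structure of an assignment}

Consider the complete graph on the \emph{nodes} $0,\dots,k$, and call its edges \emph{links}. We use $u$ and $e$ for nodes and links on the left, and $v$ and $f$ for those on the right.

The schema of $\Sigma$ has the following sorts, listed with their interpretations in dimension $d$.
\begin{itemize}
\item For each left variable $p$ and link $e$, a copy $X_{p,e}$ of the space of $p$. Likewise $Y_{q,f}$ for each right variable $q$ and link $f$.
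\item For each equation $\ve$ and links $e,f$, the set $Z_{\ve,e,f}$ of pairs $(\eta,z)$. Here $z\in\F$, and $\eta=(\eta_q)$ has an entry in the space of $q$ for each right variable $q$ of $\ve$.
\item Four copies $V,V_1,V_2,W$ of $\F^d$, and a copy of $\F$ for each scalar variable.
\end{itemize}
The \emph{value sort} of a scalar is its copy of $\F$. That of a left vector is $V$, and that of a right vector is $W$. The variables of one equation have distinct value sorts.

The \emph{cell} $(\ve,u,v)$ consists of the value sorts of the variables of $\ve$, and of the sorts $X_{p,e}$, $Y_{q,f}$, $Z_{\ve,e,f}$ with $p,q$ in $\ve$, $e\ni u$ and $f\ni v$. The scopes are the non-empty subsets of the cells and of $\{V,V_1,V_2,W\}$. We denote entries in these sorts by $x_{p,e}$, $y_{q,f}$ and $(\eta_{e,f},z_{e,f})$, and entries in value sorts by $s_p$ and $t_q$. When $\ve$ is understood, $x_e$ is the family $(x_{p,e})_p$ over its left variables; similarly for $y_f$, $s$ and $t$.

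\begin{defi}
A \emph{frame} is a triple $\omega=(u_0,v_0,\kappa)$, where $u_0,v_0$ are nodes and $\kappa$ assigns a bit to each (link, node) pair and to each (node, link) pair. The \emph{initial frame} is $(0,0,0)$.

For an assignment $\alpha=(a,b)$, the structure $\M_\omega(\alpha)$ has the following relations. The scope of each is the set of sorts of the entries that it mentions.
\begin{align*}
\Val_{p,u}&\colon\quad s_p=\sum_{e\ni u}x_{p,e}+[u=u_0]\,a_p,\\
\Val_{q,v}&\colon\quad t_q=\sum_{f\ni v}y_{q,f}+[v=v_0]\,b_q,\\
\Com_{\ve,e,f}&\colon\quad \eta_{e,f}=y_f,\\
\Hor_{\ve,e,v}&\colon\quad \beta_\ve\Big(x_e,\ \sum_{f\ni v}\eta_{e,f}+[v=v_0]\,b\Big)+\sum_{f\ni v}z_{e,f}+c_\ve\kappa(e,v)=1,\\
\Ver_{\ve,u,f}&\colon\quad \eta_{e,f}=y_f\text{ for all }e\ni u,\ \text{ and }\ [u=u_0]\,\beta_\ve(a,y_f)+\sum_{e\ni u}z_{e,f}+c_\ve\kappa(u,f)=1.
\end{align*}
In addition, the unary relation $\One$ singles out $1$ in each scalar value sort. The binary relation $\Prod$ says that the product of its arguments is $1$. It is defined on the pair of value sorts of each scalar term, and on $\{V,W\}$, $\{V_1,W\}$ and $\{V_2,W\}$.
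\end{defi}

We put $\Gamma_\omega(\alpha)=\Gamma(\M_\omega(\alpha))$, and omit $\omega$ when it is initial. Finally, $G(\alpha)=\Gamma(\alpha)^\flat$.

The vertex set of $\Gamma_\omega(\alpha)$ depends only on $\Sigma$ and $d$. A vertex contains boundedly many bits, and at most $\ell=(k+1)^2+1$ vectors from $\F^d$. So there is a constant $C$, depending only on $k$, such that
\begin{equation}\label{eq:size}
|G(\alpha)|\leq C\,|\Sigma|\,2^{\ell d},
\end{equation}
where $|\Sigma|$ is the number of equations. The graph is computable in time polynomial in this bound.

The relations $\Hor$ and $\Ver$ certify the equations, one cell at a time.

\begin{lem}\label{l:cell}
Suppose that $\alpha$ satisfies $\ve$. In $\M(\alpha)$, every tuple on the cell $(\ve,u,v)$ which satisfies all the relations $\Val$ and $\Com$ of that cell also satisfies
\begin{equation}\label{eq:cell}
\sum_{e\ni u}[\Hor_{\ve,e,v}]+\sum_{f\ni v}[\Ver_{\ve,u,f}]+\sum_{(p,q)\in T_\ve}[\Prod(s_p,t_q)]=[u=v=0]\,c_\ve .
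\end{equation}
\end{lem}
\begin{proof}
Each $z_{e,f}$ occurs once in each of the first two sums, and so cancels. By $\Com$ and $\Val$, what remains of these sums is
\[
\beta_\ve(s+[u=0]a,\ t)+[u=0]\,\beta_\ve(a,\ t+[v=0]b)=\beta_\ve(s,t)+[u=v=0]\,\beta_\ve(a,b).
\]
The third sum is $\beta_\ve(s,t)$, and $\beta_\ve(a,b)=c_\ve$.
\end{proof}

\subsection{Changes of frame}

Let $\omega=(u_0,v_0,\kappa)$. The \emph{left move} along a link $g=\{u_0,u_1\}$ replaces $u_0$ by $u_1$ and flips the bit $\kappa(g,v_0)$. The \emph{right move} along $h=\{v_0,v_1\}$ replaces $v_0$ by $v_1$ and flips $\kappa(u_0,h)$. Moves do not refer to any assignment, which is the point of the next lemma.

Call a relation \emph{valid for $\alpha$} unless it is of the form $\Hor_{\ve,e,v}$ or $\Ver_{\ve,u,f}$ for an equation $\ve$ that $\alpha$ violates.

\begin{lem}\label{l:move}
Let $\omega'$ result from $\omega$ by a move. There is a family of permutations of the sorts carrying each valid relation of $\M_\omega(\alpha)$ onto the corresponding relation of $\M_{\omega'}(\alpha)$. For a left move along $g$, it is the identity outside the sorts $X_{p,g}$ and $Z_{\ve,g,f}$. For a right move along $h$, it is the identity outside the sorts $Y_{q,h}$ and $Z_{\ve,e,h}$.
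\end{lem}
\begin{proof}
For a left move, use
\[
x_{p,g}\mapsto x_{p,g}+a_p,\qquad (\eta_{g,f},z_{g,f})\mapsto(\eta_{g,f},\ z_{g,f}+\beta_\ve(a,\eta_{g,f})).
\]
At $u\in\{u_0,u_1\}$, the change in $x_{p,g}$ cancels the change in $[u=u_0]a_p$, so $\Val_{p,u}$ is preserved. At the same nodes, when $\eta_{g,f}=y_f$, the change in $z_{g,f}$ cancels the change in $[u=u_0]\beta_\ve(a,y_f)$. So $\Ver_{\ve,u,f}$ is preserved. The left-hand side of $\Hor_{\ve,g,v}$ changes by
\[
\beta_\ve\Big(a,\sum_{f\ni v}\eta_{g,f}+[v=v_0]b\Big)+\sum_{f\ni v}\beta_\ve(a,\eta_{g,f})+[v=v_0]c_\ve=[v=v_0]\big(\beta_\ve(a,b)+c_\ve\big),
\]
which vanishes if $\alpha$ satisfies $\ve$. No other relation is affected.

For a right move, use
\[
y_{q,h}\mapsto y_{q,h}+b_q,\qquad (\eta_{e,h},z_{e,h})\mapsto(\eta_{e,h}+b,\ z_{e,h}).
\]
This preserves $\Val$ and $\Com$. It also preserves $\sum_{f\ni v}\eta_{e,f}+[v=v_0]b$, and hence $\Hor$. The sum in $\Ver_{\ve,u,h}$ changes by $[u=u_0](\beta_\ve(a,b)+c_\ve)$, which again vanishes if $\alpha$ satisfies $\ve$.
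\end{proof}

\section{The Cover of a System}\label{s:cover}

Throughout this section, $\Sigma$ is any bilinear system, solvable or not.

\subsection{A process without a structure}

Give each scope a \emph{location} $(u,v)$, chosen so that the scope is contained in some cell $(\ve,u,v)$. If it is contained in no cell, choose $(0,0)$. A scope, or a vertex with that scope, is \emph{clear} for $(u_0,v_0,\kappa)$ if its location satisfies $u\neq u_0$ and $v\neq v_0$.

A relation on a clear scope does not depend on the assignment. Indeed, the scope of $\Val_{p,u'}$ or $\Ver_{\ve,u',f}$ involves all $k$ links at $u'$, so its location has first coordinate $u'$. Similarly, the scope of $\Val_{q,v'}$ or $\Hor_{\ve,e,v'}$ has second coordinate $v'$. So all the terms containing $a$ or $b$ vanish.

Suppose that at most $k-1$ pebbles lie on vertices clear for $\omega$, and that another is to be placed in a scope with location $(u,v)$. We \emph{update} the frame in two steps.
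\begin{enumerate}[label=(\roman*)]
\item If $u=u_0$, make the left move to the least node $u_1\neq u_0$ which is not the first coordinate of the location of one of these pebbles. There is such a node, as there are $k+1$ nodes.
\item If $v=v_0$, make the analogous right move.
\end{enumerate}
Afterwards, the old pebbles and the new scope are all clear. The update depends only on the frame and the scopes involved. The links used do not meet the corresponding coordinates of the old locations. Hence the permutations of Lemma~\ref{l:move} fix the old pebbled vertices. The colours of these vertices are unchanged as well, since the flipped bits of $\kappa$ occur only in relations that were not clear.

\begin{defi}
A state of the process $\T(\Sigma,d)$ is a pair $(\omega,s)$. Here $\omega$ is a frame, and $s$ is a partial map from $\{1,\dots,k\}$ to the vertices of dimension $d$ which are clear for $\omega$. Its label is the atomic type of $s$ in $\Gamma_\omega(\alpha)$, for any assignment $\alpha$ of dimension $d$. For each vertex $x$ it has the $j$-successor $(\omega',s[j\mapsto x])$, where $\omega'$ is the update for the scope of $x$ and the pebbles other than $j$. The initial state has the initial frame and no pebbles.
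\end{defi}

The number of frames depends only on $k$. So $\T(\Sigma,d)$ and $\T(\Sigma,d)^\flat$ are computable from $\Sigma$ in time polynomial in $|\Sigma|\,2^d$.

\begin{prop}\label{p:cover}
Let $\alpha$ be an assignment of dimension $d$. After erasing the colours of the relations that are not valid for $\alpha$, we have $\Pi(\Gamma(\alpha))\approx\T(\Sigma,d)$. In particular, if $\alpha$ is a solution, then $\Pi(G(\alpha))\approx\T(\Sigma,d)^\flat$.
\end{prop}
\begin{proof}
Erase these colours everywhere. Relate a state $s$ of $\Pi(\Gamma(\alpha))$ to a state $(\omega,\theta\circ s)$ whenever $\theta\colon\Gamma(\alpha)\to\Gamma_\omega(\alpha)$ is an isomorphism and $\theta\circ s$ is clear for $\omega$. The initial states are related, and related states have equal labels.

Fix such a pair and a pebble $j$. For each scope $\sigma$, let $\omega_\sigma$ be the update for $\sigma$ and the pebbles other than $j$. Lemma~\ref{l:move} gives an isomorphism $\mu_\sigma\colon\Gamma_\omega(\alpha)\to\Gamma_{\omega_\sigma}(\alpha)$ which fixes those pebbles. Send each vertex $x$ of scope $\sigma$ to $\mu_\sigma\theta(x)$. This is a bijection on each scope, and hence on all vertices. The isomorphism $\mu_\sigma\theta$ shows that the $j$-successors indexed by $x$ and by $\mu_\sigma\theta(x)$ are related.

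The last assertion follows by Lemma~\ref{l:flat}(a).
\end{proof}

\subsection{Changing the dimension}

Without counting, the cover does not even determine the dimension. Put $d_0=k\ell$.

\begin{prop}\label{p:dimension}
If $d,d'\geq d_0$, then $\T(\Sigma,d)\sim\T(\Sigma,d')$.
\end{prop}
\begin{proof}
Call the vectors occurring in the sorts $X,V,V_1,V_2$ \emph{left}, and those in $Y,Z,W$ \emph{right}. Relate two states if they have the same frame and domain, their pebbled vertices have the same scopes and the same bits, and the following holds. There are linear isomorphisms $\phi\colon A\to A'$ and $\psi\colon B\to B'$, between the spans of their left vectors and of their right vectors respectively, which match corresponding entries and satisfy $\phi x\cdot\psi y=x\cdot y$.

Related states have equal labels, because labels are determined by the frame, scopes, bits, linear relations and dot products. When a pebble is moved, restrict $\phi$ and $\psi$ to the spans given by the other pebbles. Answer in the same scope and with the same bits, so that the frames are updated alike.

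It remains to match the new vectors, one at a time. Let $x$ be a new left vector. If $x\in A$, answer $\phi x$. Otherwise we need $x'\notin A'$ with $x'\cdot\psi y=x\cdot y$ for all $y\in B$. These linear conditions have $2^{d'-\dim B}$ solutions. Fewer than $k\ell\leq d'$ vectors have been matched so far, so this number exceeds $|A'|=2^{\dim A}$. Hence $x'$ exists, and we extend $\phi$ linearly. Right vectors, and moves in the other process, are treated symmetrically.
\end{proof}

\section{Recovering Solutions}\label{s:recover}

We now show that a graph with the cover of $\Sigma$ must contain a solution. We do not assume that $\Sigma$ is solvable, nor that the graph is one of those constructed above.

\begin{thm}\label{t:recover}
Let $d\geq1$, and let $H$ be a graph with $\Pi(H)\sim\T(\Sigma,d)^\flat$. From $\Sigma$ and $H$ we can compute in polynomial time a solution of $\Sigma$, of some dimension $d'\geq 0$ with $2^{d'}\leq|H|$.
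\end{thm}

The first step is to transfer the local properties of our structures to $H$.

\begin{lem}\label{l:transfer}
Under these assumptions, we can compute from $\Sigma$ and $H$ a structure $\M'$ for the schema of $\Sigma$, with sorts of size at most $|H|$, satisfying the following.
\begin{enumerate}[label=(\alph*)]
\item For all $(x_{p,e})_{e\ni u}$ there is $s_p$ satisfying $\Val_{p,u}$, and likewise for $\Val_{q,v}$. For every $y_f$ there is an element of $Z_{\ve,e,f}$ satisfying $\Com_{\ve,e,f}$.
\item On each cell, the relations $\Val$ and $\Com$ imply equation~\eqref{eq:cell}.
\item For scalar terms, $[\Prod(s_p,t_q)]=[\One(s_p)]\,[\One(t_q)]$.
\item The set $U$ of functions $[\Prod(s,-)]\colon W\to\F$, for $s\in V$, is closed under addition.
\end{enumerate}
\end{lem}
\begin{proof}
Items (a)--(c) are families of scoped sentences. Item (d) follows from three more. For $i=1,2$,
\[
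\forall s\in V\ \exists s_i\in V_i\ \forall t\in W\quad [\Prod(s,t)]=[\Prod(s_i,t)],
\]
and
\[
\forall s_1\in V_1\ \forall s_2\in V_2\ \exists s\in V\ \forall t\in W\quad [\Prod(s,t)]=[\Prod(s_1,t)]+[\Prod(s_2,t)].
\]
Each of these sentences mentions the relations $\Hor$ and $\Ver$ of at most one equation $\ve$. Choose an assignment $\alpha$ of dimension $d$ satisfying that equation. The sentence holds in $\M(\alpha)$, by Lemma~\ref{l:cell} in case (b) and by inspection otherwise. So its translation from Lemma~\ref{l:sorted} holds in $\Gamma(\alpha)$. The translation mentions no relation invalid for $\alpha$, and therefore holds in $\T(\Sigma,d)$ by Proposition~\ref{p:cover}. The same applies to the sentence $\chi$.

By Lemma~\ref{l:flat}(b), all these sentences hold in $H^\sharp$. Let $\M'$ be the structure that $H^\sharp$ determines by Lemma~\ref{l:sorted}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:recover}]
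In $\M'$, choose an element of each sort $X_{p,e}$ and $Y_{q,f}$. By (a), choose an element of each $Z_{\ve,e,f}$ satisfying $\Com_{\ve,e,f}$. Also choose values $s_{p,u}$ and $t_{q,v}$ satisfying $\Val_{p,u}$ and $\Val_{q,v}$, for all nodes $u,v$. We always take the first suitable vertex of $H$.

These choices give a tuple on each cell, and it satisfies~\eqref{eq:cell} by (b). Fix $\ve$, and sum over all pairs $(u,v)$. Each $[\Hor_{\ve,e,v}]$ occurs twice, once for each end of $e$, and it is evaluated on the same elements both times. The same is true of each $[\Ver_{\ve,u,f}]$. Therefore,
\begin{equation}\label{eq:sum}
\sum_{(p,q)\in T_\ve}\ \sum_{u,v}\ [\Prod(s_{p,u},t_{q,v})]=c_\ve.
\end{equation}
For scalars, put $a_p=\sum_u[\One(s_{p,u})]$ and $b_q=\sum_v[\One(t_{q,v})]$. By (c), the inner sum in~\eqref{eq:sum} is then $a_pb_q$.

By (d), $U$ is a vector space. Its dimension $d'$ satisfies $2^{d'}=|U|\leq|V|\leq|H|$. For vector variables, put
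\[
a_p=\sum_u[\Prod(s_{p,u},-)]\in U,\qquad b_q=\sum_v(\text{evaluation at }t_{q,v})\in U^*.
\]
The inner sum in~\eqref{eq:sum} is then $b_q(a_p)$. Writing these vectors in a basis of $U$ and its dual basis gives the required solution.
\end{proof}

\section{Inversion and Canonisation}\label{s:main}

All the results below hold for each fixed $k\geq3$, and concern uncoloured graphs. The lower bounds therefore apply to relational structures in general.

\subsection{Inversion}

\begin{thm}\label{t:inversion}
Deciding whether a given process is the $C^k$-invariant of a graph is NP-complete. The $C^k$-invariant has a polynomial-time inversion if, and only if, $\PT=\NP$.
\end{thm}
\begin{proof}
The size of the required graph can be read from the input, in unary, and a candidate can be checked in polynomial time. So the decision problem is in NP, and if $\PT=\NP$ a graph can be found in polynomial time.

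Given a circuit $D$, compute $\Pp=\red(\T(\Sigma(D),1)^\flat)$, with $\Sigma(D)$ as in Example~\ref{e:circuit}. If $D$ is satisfiable, then $\Sigma(D)$ has a solution $\alpha$ of dimension $1$, and $\Pp=\inv(G(\alpha))$ by Proposition~\ref{p:cover}. Conversely, if $\Pp=\inv(H)$, then $\Pi(H)\approx\T(\Sigma(D),1)^\flat$, and $D$ is satisfiable by Theorem~\ref{t:recover}. This proves NP-hardness.

A polynomial-time inversion would solve the decision problem: run it with a clock, and compute the invariant of its output.
\end{proof}

\subsection{Canonisation with counting}

A canonisation is given a graph, rather than an invariant, so it could be easier to compute than an inversion. Say that a function $F$ on binary strings is \emph{length-determining} if $F(x)=F(y)$ implies $|x|=|y|$. Its \emph{kernel} is the equivalence relation $F(x)=F(y)$. Canonisation for kernels was studied by Blass and Gurevich \cite{BG84}, and by Fortnow and Grochow \cite{FG11}. The next result says that $C^k$-equivalence is a hardest case of this problem.

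\begin{thm}\label{t:counting}
The following statements are equivalent:
\begin{enumerate}[label=(\arabic*)]
\item $C^k$-equivalence of graphs has a polynomial-time canonisation.
\item The kernel of every length-determining polynomial-time function has a polynomial-time canonisation.
\end{enumerate}
\end{thm}
\begin{proof}
$(2)\Rightarrow(1)$. On adjacency matrices, $\inv$ is length-determining. Extend it injectively to the other strings, using different values.

$(1)\Rightarrow(2)$. Let $F$ be such a function, and let $x$ have length $n\geq1$. Build a circuit $D$, depending only on $n$ and $F(x)$, which accepts the strings $y$ of length $n$ with $F(y)=F(x)$. The input $x$ gives a solution $\alpha_x$ of $\Sigma(D)$, of dimension $1$. Let $H$ be the canonical representative of $G(\alpha_x)$. By Proposition~\ref{p:cover}, Theorem~\ref{t:recover} applies to $H$. It yields an input $g(x)$ accepted by $D$, so that $F(g(x))=F(x)$.

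If $F(y)=F(x)$, then $y$ leads to the same circuit. The graphs $G(\alpha_x)$ and $G(\alpha_y)$ are $C^k$-equivalent, by Proposition~\ref{p:cover}. So $y$ leads to the same graph $H$, and $g(y)=g(x)$.
\end{proof}

The deduction of the following consequences from (2) is as in \cite{BG84,FG11}.

\begin{cor}
If $C^k$-equivalence of graphs has a polynomial-time canonisation, then $\NP=\mathrm{UP}$ and the polynomial hierarchy collapses to its second level.
\end{cor}
\begin{proof}
Take a language in NP, with witnesses whose length depends only on the instance. Use a pairing $\langle z,w\rangle$ whose length depends only on $|z|$ and $|w|$. Put $F(\langle z,w\rangle)=0z$ if $w$ is a witness for $z$, and $F(x)=1x$ for all other strings $x$. By Theorem~\ref{t:counting}, the kernel of $F$ has a polynomial-time canonisation $g$.

Each positive instance $z$ has exactly one witness $w$ such that $g$ fixes $\langle z,w\rangle$. Hence $\NP=\mathrm{UP}$. In particular, some nondeterministic polynomial-time machine outputs exactly one satisfying assignment of each satisfiable formula. By the main theorem of \cite{HNOS96}, the existence of such a machine collapses the polynomial hierarchy to its second level.
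\end{proof}

\subsection{Canonisation without counting}

Here equivalent graphs may differ in size. We use this to force a canonisation to find a satisfying input that it was not given.

\begin{thm}\label{t:plain}
$L^k$-equivalence of graphs has a polynomial-time canonisation if, and only if, $\PT=\NP$.
\end{thm}
\begin{proof}
Bisimilarity of processes is decidable in polynomial time. So if $\PT=\NP$, we can find the least graph equivalent to a given one, ordering first by size and then lexicographically.

Conversely, suppose we have a polynomial-time canonisation. Choose an integer $r\geq1$ such that it sends each graph with $N\geq2$ vertices to one with at most $N^r$ vertices. Let $D$ be a circuit with $n$ wires, and put $L=\lceil 2r\log_2 n\rceil$. We may assume that $n$ is large, so that $L\geq d_0$ and $L^2\leq n$. We may also assume that $D$ rejects the all-zero input.

Extend $\Sigma_0(D)$ to a system $\Sigma$ by adding vector variables $p_i,q_i$, for $1\leq i\leq L$, and the equations
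\[
p_i\cdot q_j=0\quad(i\neq j),\qquad\qquad p_i\cdot q_i+o^L\cdot1^R=1 .
\]
Then $|\Sigma|=O(n)$. The all-zero input, with $p_i=q_i$ the $i$-th standard basis vector, gives a solution $\alpha$ of dimension $L$. By~\eqref{eq:size}, we can compute $G(\alpha)$ and its canonical representative $H$ in time polynomial in $n$. We claim that $D$ is satisfiable if, and only if, $|H|<2^L$.

Suppose that $D$ is satisfiable. A satisfying input, with all vectors zero, gives a solution $\alpha_0$ of dimension $d_0$. By Propositions~\ref{p:cover} and~\ref{p:dimension}, and Lemma~\ref{l:flat}(a), the graphs $G(\alpha_0)$ and $G(\alpha)$ are $L^k$-equivalent. So $H$ is also the representative of $G(\alpha_0)$, which has $O(n)$ vertices by~\eqref{eq:size}. Hence $|H|=O(n^r)$, and this is less than $n^{2r}\leq2^L$ for large $n$.

Suppose that $D$ is unsatisfiable. In every solution of $\Sigma$ the output wire has value $0$, so $(p_i\cdot q_j)_{i,j}$ is the identity matrix and the dimension is at least $L$. By Theorem~\ref{t:recover}, $|H|\geq2^L$.

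Thus, circuit satisfiability is decidable in polynomial time.
\end{proof}

\begin{rem}
The bound $k\geq3$ is optimal, since $L^2$ and $C^2$ have polynomial-time canonisation \cite{Ott97b}. In our argument, the third variable is what forces the tuples on each cell to exist (Lemma~\ref{l:sorted}). The summation leading to~\eqref{eq:sum} relies on all of them.
\end{rem}

\section{Further Directions}

For the pebbling cover, comparing the covers of two graphs is easy, while deciding whether a process is the cover of any graph is NP-complete. Several questions remain.
\begin{itemize}
\item Canonisation is one way of obtaining a logic for the polynomial-time queries invariant under $C^k$-equivalence. Our results close this route unless the polynomial hierarchy collapses, but they do not decide whether such a logic exists.
\item We have not shown that canonisation for $C^k$ implies $\PT=\NP$. By Theorem~\ref{t:counting}, this is now a question about kernels of polynomial-time functions, and its answer does not depend on $k\geq3$.
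\item The problem of recognising covers makes sense for any resource-indexed arboreal adjunction whose processes have finite presentations. It would be interesting to find axiomatic conditions which separate the tractable cases, such as two pebbles, from the hard ones.
\end{itemize}

\end{document}
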